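\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{step}{Step}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Mat}{\mathbf{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\dpr}{^{\prime\prime}}
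\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[W$^*$-superrigidity for free Bogoljubov actions]{W$^*$-superrigidity for ${\rm II_1}$ factors arising from free Bogoljubov actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countable dense subgroup of the orthogonal group of an infinite dimensional real Hilbert space $H_\R$, with $-1 \notin G$, and let $M = \Gamma(H_\R)\dpr \rtimes G$ be the crossed product by the free Bogoljubov action. We prove that if $G$ is a free group, or any other Cartan-rigid group, then $M$ determines both $G$ and its representation, among all faithful orthogonal representations of all countable groups. This applies to a generic representation of $\F_n$, $n \geq 2$. For arbitrary $G$, we show that $M$ determines the subalgebra $\LL(G)$ and the Gaussian crossed product, and we find all the ways of writing $M$ as the crossed product of a factor by a torsion-free non-elementary hyperbolic group. We also show that, for such hyperbolic groups, the crossed products given by faithful representations with non-discrete image are classified by cocycle conjugacy of the actions.
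\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

An orthogonal representation $\pi : G \to \cO(H_\R)$ of a countable group has a commutative second quantization and a free one. The first is the {\em Gaussian action} of $G$ on a probability space $X_\pi$ (see \cite{Ke10}). The second is the {\em free Bogoljubov action} $\sigma_\pi$ on Voiculescu's algebra $\Gamma(H_\R)\dpr \cong \LL(\F_{\dim H_\R})$, which moves the semicircular generators by the rule $\sigma_\pi(g)(W(h)) = W(\pi(g)h)$ (see \cite{VDN92}). We write
$$M(G, \pi) = \Gamma(H_\R)\dpr \rtimes_{\sigma_\pi} G.$$

Much is known about the internal structure of these algebras. Houdayer and Shlyakhtenko \cite{HS11} studied normalizers and strong solidity for amenable $G$. Houdayer \cite{Ho14} dealt with arbitrary groups, and obtained a fullness criterion, a dichotomy for normalizers and a description of the amenable extensions of $\LL(G)$. Further results can be found in \cite{KV19, HT18}.

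Far less is known about the isomorphism problem: how much of the pair $(G, \pi)$ can be recovered from $M(G, \pi)$? For $G = \Z$, Raum \cite{Ra14} separated several classes of representations, but he also found many coincidences. For instance, all faithful two dimensional representations have the same crossed product. For $G = \R$, the related rigidity theorems of \cite{HSV19, KS20} recover a joint measure class of the tensor powers of $\pi$, while \cite{Ch26} provides new isomorphisms. For free groups, the outlook is at first sight worse. All the nonabelian free group factors are isomorphic \cite{OAI26} (see also \cite{Sh26}), so the crossed product $M(\F_n, \lambda) \cong \LL(\F_{n+1})$ of the regular representation does not even retain $n$. Moreover, no free ergodic probability measure preserving (pmp) action of $\F_n$ is W$^*$-superrigid in the sense of \cite{PV10, Io11}, since it is orbit equivalent to an action of $\Z^2 \ast \F_{n-1}$.

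We show that, in spite of this, $M(\F_n, \pi)$ remembers everything when $\pi$ is generic.

\subsection*{W$^*$-superrigidity}

We call $\pi : G \to \cO(H_\R)$ a {\em dense representation} if $H_\R$ is infinite dimensional, $\pi$ is faithful, $\pi(G)$ is dense in $\cO(H_\R)$ for the strong topology, and $-1 \notin \pi(G)$. The last condition is automatic when $G$ has trivial center. As in \cite{PV14a}, a group $G$ is {\em $\mathcal C$-rigid} if $\LL^\infty(X)$ is the only Cartan subalgebra of $\LL^\infty(X) \rtimes G$, up to unitary conjugacy, for each free ergodic pmp action $G \curvearrowright X$. Examples are the nonabelian free groups \cite{PV14a}, the non-elementary hyperbolic groups \cite{PV14b} and the free products $G_1 \ast G_2$ with $|G_1| \geq 2$ and $|G_2| \geq 3$ \cite{Io15}.

\begin{letterthm}\label{thmA}
Let $\pi : G \to \cO(H_\R)$ be a dense representation of a $\mathcal C$-rigid group. Let $\rho : \Lambda \to \cO(K_\R)$ be an arbitrary faithful representation of an arbitrary countable group, and let $\Theta : M(G, \pi) \to M(\Lambda, \rho)$ be a $\ast$-isomorphism.

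Then there are a group isomorphism $\delta : G \to \Lambda$, a surjective isometry $T : H_\R \to K_\R$, a character $\gamma : G \to \T$ and a unitary $w \in M(\Lambda, \rho)$ such that
$$T \pi(g) = \rho(\delta(g)) T, \qquad w^* \Theta(u_g) w = \gamma(g) v_{\delta(g)}, \qquad w^* \Theta(W(h)) w = W(Th)$$
for all $g \in G$ and $h \in H_\R$.
\end{letterthm}

Here $u_g$ and $v_s$ denote the canonical unitaries of the two crossed products. Dense representations are plentiful, and every countable group embeds into a group to which Theorem \ref{thmA} applies (see Proposition \ref{generic}).

\begin{lettercor}\label{corB}
$(1)$ For $2 \leq n < \infty$, there is a dense $G_\delta$ set $\mathcal T_n \subset \Hom(\F_n, \cO(\ell^2_\R))$ with the following property. If $\pi \in \mathcal T_n$ and $\rho \in \mathcal T_m$, then $M(\F_n, \pi) \cong M(\F_m, \rho)$ if and only if $n = m$ and $\pi \cong \rho \circ \delta$ for an automorphism $\delta$ of $\F_n$.

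$(2)$ For $(G, \pi)$ as in Theorem \ref{thmA}, we have $\Out(M(G, \pi)) \cong \Hom(G, \T) \rtimes (\mathcal N / \pi(G))$, where $\mathcal N$ is the normalizer of $\pi(G)$ in $\cO(H_\R)$.
\end{lettercor}

\subsection*{Dense representations of arbitrary groups}

Most of the proof of Theorem \ref{thmA} requires nothing of the group $G$.

\begin{letterthm}\label{thmC}
Let $\pi$ be a dense representation of an arbitrary countable group $G$, and let $\Lambda$, $\rho$, $\Theta$ be as in Theorem \ref{thmA}. After composing $\Theta$ with an inner automorphism, the following hold.
\begin{enumerate}
\item $\Theta(\LL(G)) = \LL(\Lambda)$, and $\Theta$ preserves the gradings by word length.
\item The restriction of $\Theta$ to $\LL(G)$ extends to a $\ast$-isomorphism of the Gaussian crossed products $\LL^\infty(X_\pi) \rtimes G \to \LL^\infty(X_\rho) \rtimes \Lambda$.
\end{enumerate}
\end{letterthm}

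The argument has three parts. First, the unitaries $u_g$ with $\pi(g)$ close to $1$ almost commute with $\Gamma(H_\R)\dpr$. Popa's spectral gap principle \cite{Po08} makes them rigid for the malleable deformation of $M(\Lambda, \rho)$, and the Roelcke precompactness of $\cO(H_\R)$ \cite{Us98} spreads this rigidity to all of $G$. These almost commuting unitaries take over the role of the nonamenable centralizers in \cite{Ra14, HSV19}. The spectral gap itself comes from Houdayer's dichotomy \cite[Theorem B]{Ho14} and from a new result on irreducible subfactors, valid for every $\rho$ (Theorem \ref{irreducible}).

Second, the bimodule of words of length two has a two dimensional endomorphism algebra. Hence the flip of the two letters, which is not part of the free structure, is nevertheless preserved by $\Theta$. Third, the flip allows us to pass from the full Fock space to the symmetric one, and so to the Gaussian actions. Theorem \ref{thmA} then follows from uniqueness of the Cartan subalgebra and a form of Popa's conjugacy criterion \cite{Po06b}.

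\subsection*{Crossed products by hyperbolic groups}

When $\Lambda$ is hyperbolic, we may allow it to act in an arbitrary way on an arbitrary factor.

\begin{letterthm}\label{thmD}
Let $\pi : G \to \cO(H_\R)$ be a dense representation of an arbitrary countable group. Suppose that $M(G, \pi) = P \rtimes \Lambda$, where $\Lambda$ is a torsion-free non-elementary hyperbolic group acting on a finite factor $P$. Then there is a surjective homomorphism $\delta : G \to \Lambda$ such that, after a unitary conjugacy, $P = \Gamma(H_\R)\dpr \rtimes \ker \delta$ and $u_g \in P v_{\delta(g)}$ for all $g \in G$.
\end{letterthm}

For example, if $\pi \in \mathcal T_n$ and $m \geq 2$, then $M(\F_n, \pi)$ is a crossed product of a factor by $\F_m$ exactly when $m \leq n$. For $m = n$, the decomposition is unique because $\F_n$ is Hopfian.

In our last result, density is weakened to non-discreteness. This is the case complementary to the hypothesis of \cite[Theorem A]{Ho14}. It includes all faithful finite dimensional representations, such as the embeddings $\F_n \to {\rm SO}(3)$.

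\begin{letterthm}\label{thmE}
Let $G$, $\Lambda$ be torsion-free non-elementary hyperbolic groups with faithful representations $\pi : G \to \cO(H_\R)$ and $\rho : \Lambda \to \cO(K_\R)$. Assume that $\pi(G)$ is not discrete in $\cO(H_\R)$. Then every $\ast$-isomorphism $M(G, \pi) \to M(\Lambda, \rho)$ carries $\Gamma(H_\R)\dpr$ onto a unitary conjugate of $\Gamma(K_\R)\dpr$. The two factors are isomorphic if and only if $\sigma_\pi$ and $\sigma_\rho \circ \delta$ are cocycle conjugate for some isomorphism $\delta : G \to \Lambda$.
\end{letterthm}

The regular representations of $\F_2$ and $\F_3$ show that non-discreteness cannot be omitted. Mixing representations have discrete image, and our methods do not settle their isomorphism problem.

\subsection*{Notations}

Groups are countable and the spaces $H_\R$, $K_\R$ are separable, with complexifications $H$, $K$. Unless stated otherwise, $\cO(H_\R)$ carries the strong topology. We fix a free ultrafilter $\omega$ on $\N$. A subalgebra $D \subset M$ is {\em irreducible} if $D' \cap M = \C$, and {\em regular} if its normalizer $\mathcal N_M(D)$ generates $M$.

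\tableofcontents

\section{Preliminaries}

\subsection{Intertwining and relative amenability}

Let $C, D$ be unital von Neumann subalgebras of a tracial von Neumann algebra $M$ with separable predual. Following Popa \cite{Po06a}, we write $D \preceq_M C$ if there are a projection $q \in \Mat_r(C)$, a unital normal $\ast$-homomorphism $\varphi : D \to q\Mat_r(C)q$ and a nonzero partial isometry $w \in \Mat_{1,r}(M)q$ such that $xw = w\varphi(x)$ for all $x \in D$. If this fails, every group of unitaries generating $D$ contains a sequence $(u_n)$ with $\|E_C(x u_n y)\|_2 \to 0$ for all $x, y \in M$ (see \cite[Theorem 2.1 and Corollary 2.3]{Po06a}).

One says that $D$ is {\em amenable relative to} $C$ if the basic construction $\langle M, e_C \rangle$ has a $D$-central state extending the trace of $M$. Equivalently, the $M$-$D$-bimodule $\LL^2(M)$ is weakly contained in $\LL^2(M) \otimes_C \LL^2(M)$ (see \cite[Theorem 2.1]{OP10}).

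\begin{lem}\label{minimal}
If $D$ is irreducible and $D \preceq_M C$, we can choose $q, \varphi, w$ so that $ww^* = 1$, $\varphi(D)' \cap q\Mat_r(C)q = \C q$, and the algebra $R = \varphi(D)' \cap q\Mat_r(M)q$ has a nonzero finite dimensional direct summand.
\end{lem}

\begin{proof}
For any choice, $wRw^* \subset D' \cap M = \C$. So $ww^* = 1$, and $w^*w$ is a minimal projection of the finite von Neumann algebra $R$. If $z$ is its central support, $Rz$ is finite dimensional. Multiplication by $z$ is then a unital normal homomorphism from $R_0 = R \cap \Mat_r(C)$ to a finite dimensional algebra, so $R_0$ has a minimal projection $q_0$ with $q_0 z \neq 0$. Take a partial isometry $y \in Rz$ with $yy^* = w^*w$ and $y^*y \leq q_0$, and replace $(q, \varphi, w)$ by $(q_0, \varphi(\cdot) q_0, wy)$.
\end{proof}

\subsection{The grading by word length}

Let $\pi : G \to \cO(H_\R)$ be any orthogonal representation, and put $M = M(G, \pi)$, $Q = \Gamma(H_\R)\dpr$ and $B = \LL(G)$. The algebra $Q$ acts on the full Fock space $\cF(H) = \C\Omega \oplus \bigoplus_{n \geq 1} H^{\otimes n}$. It is generated by the operators $W(h) = \ell(h) + \ell(h)^*$, $h \in H_\R$, where $\ell(h)$ is the left creation operator. For $\xi \in H^{\otimes n}$, there is a unique $W(\xi) \in Q$ with $W(\xi)\Omega = \xi$. One has $\|W(\xi)\|_\infty \leq (n+1)\|\xi\|$, and $W(\xi)W(\eta)\Omega$ is the sum over $k \geq 0$ of the contractions of the last $k$ letters of $\xi$ against the first $k$ letters of $\eta$ (see \cite[Section 5.3]{BS98}). If $\pi$ is faithful and $\dim H_\R \geq 2$, then $Q$ is irreducible in $M$ \cite[Theorem 5.1]{HS11}.

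Sending $xu_g$ to $x\Omega \otimes \delta_g$, we decompose the $B$-$B$-bimodule $\LL^2(M)$ as
$$\LL^2(M) = \bigoplus_{n \geq 0} \cH_n, \qquad \cH_n = H^{\otimes n} \otimes \ell^2(G).$$
The elements of $\cH_n$, and the matrices with entries in $\cH_n$, are said to have {\em degree} $n$. We denote by $P_n$ the projection onto $\cH_n$. The symmetric group $S_n$ acts on $\cH_n$ by permuting the letters. This action is $B$-bimodular, and its fixed space is denoted by $\cH_n^{\sym}$.

If $x, y \in M$ have degree one and $\xi, \eta \in \cH_n$, then
\begin{equation}\label{fock}
\langle P_{n+1}(x\xi), P_{n+1}(y\eta) \rangle = \langle E_B(y^*x)\xi, \eta \rangle,
\end{equation}
as one checks on Fourier expansions. The same holds for matrices over $M$. Thus $x \otimes \xi \mapsto P_{n+1}(x\xi)$ identifies $\cH_1 \otimes_B \cH_n$ with $\cH_{n+1}$. Note that this identification depends only on $M$ and its grading.

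\begin{lem}\label{square}
Let $x \in \Mat_r(M)$ be a nonzero element of degree $n \geq 1$. Then $\sum_i (xx^*)_{ii}$ is orthogonal neither to $\cH_{2n}$ nor to $\cH_2^{\sym}$.
\end{lem}

\begin{proof}
The expectation of this element onto $Q$ is $\sum_\xi W(\xi)W(\xi)^*$, where $W(\xi)$ runs through the Fourier coefficients of the entries of $x$. For $1 \leq k \leq n$ and $h_1, \dots, h_k \in H_\R$, the product formula gives
$$\langle W(\xi)W(\xi)^*\Omega, h_1 \otimes \cdots \otimes h_k \otimes h_k \otimes \cdots \otimes h_1 \rangle = \|\ell(h_k)^* \cdots \ell(h_1)^* \xi\|^2.$$
The sum over $\xi$ is positive for suitable $h_1, \dots, h_k$. Take $k = n$ and $k = 1$.
\end{proof}

\subsection{The malleable deformation}

The rotations of $H_\R \oplus H_\R$ induce trace preserving automorphisms $\theta_t$ of $M(G, \pi \oplus \pi) \supset M$. For $x \in M$, the number $\tau(\theta_t(x)x^*)$ is real and
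\begin{equation}\label{theta}
\|\theta_t(x) - x\|_2^2 = 2 \sum_{n \geq 0} \left( 1 - \cos^n(\tfrac{\pi t}{2}) \right) \|P_n x\|_2^2.
\end{equation}
This is an increasing function of $t \in [0,1]$. We will use three results of Houdayer, which hold for every orthogonal representation.

\begin{theo}[{\cite[Theorems B, 2.10 and 6.5]{Ho14}}]\label{houdayer}
Let $D \subset M$ be an irreducible subfactor.
\begin{enumerate}
\item If $D$ is amenable relative to $B$, then $D \preceq_M B$ or $\mathcal N_M(D)\dpr$ is amenable relative to $B$.
\item If $\inf_{u \in \mathcal U(D)} \tau(\theta_t(u)u^*) > 0$ for some $t \in (0,1)$, then $D \preceq_M B$.
\item If $D$ is not amenable relative to $B$, then $\|\theta_t^\omega(x) - x\|_2 \to 0$ as $t \to 0$, uniformly on the unit ball of $D' \cap M^\omega$.
\end{enumerate}
\end{theo}

\section{Dense representations}

In the next three statements, $\pi : G \to \cO(H_\R)$ is a dense representation and $G$ has the topology induced by $\pi$. The first one is the Roelcke precompactness of $\cO(H_\R)$ (see \cite{Us98}), read in $G$.

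\begin{lem}\label{roelcke}
For every neighborhood $V$ of $e$ in $G$, there is a finite set $F \subset G$ such that $G = VFV$.
\end{lem}

\begin{proof}
We may take $V = \{g : \|\pi(g)h_i - h_i\| < \varepsilon \text{ for } 1 \leq i \leq d\}$. Let $Z_g : \R^{2d} \to H_\R$ be the operator with columns $h_1, \dots, h_d, \pi(g)h_1, \dots, \pi(g)h_d$. The matrices $|Z_g|$ form a bounded set. So there is a finite set $F \subset G$ such that each $g \in G$ satisfies $\| \, |Z_g| - |Z_f| \, \| < \varepsilon$ for some $f \in F$. By polar decomposition, $\|SZ_f - Z_g\| < \varepsilon$ for some $S \in \cO(H_\R)$. By density, we can take $S = \pi(a)$ with $a \in G$. Then $a \in V$ and $(af)^{-1}g \in V$.
\end{proof}

\begin{lem}\label{support}
Let $\sigma$ be a unitary representation of $G$ on a Hilbert space $L$, and let $G$ act on $L \otimes \ell^2(G)$ by $k \cdot (\eta \otimes \delta_g) = \sigma(k)\eta \otimes \delta_{kgk^{-1}}$. For $m \geq 0$, every bounded equivariant operator $S : H^{\otimes m} \to L \otimes \ell^2(G)$ takes its values in $L \otimes \C\delta_e$.
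\end{lem}

\begin{proof}
Write $S\xi = \sum_g \eta_g \otimes \delta_g$ and suppose that $\eta_g \neq 0$. For $k$ near $e$, we have $\|k \cdot S\xi - S\xi\| < \|\eta_g\|/2$, so that $kgk^{-1}$ lies in the finite set $\{g' : \|\eta_{g'}\| > \|\eta_g\|/2\}$. As $G$ is a Hausdorff topological group, $kgk^{-1} = g$ for all $k$ in a smaller neighborhood of $e$. By density, the centralizer of $\pi(g)$ is an open subgroup of the connected group $\cO(H_\R)$. Hence $\pi(g) = \pm 1$, and $g = e$.
\end{proof}

Together with the Schur--Weyl duality of Kirillov and Olshanski \cite{Ki73, Ol78}, whose short proof we include, this describes the $B$-$B$-bimodule $\LL^2(M)$.

\begin{prop}\label{commutant}
Every bounded $B$-bimodular operator on $\LL^2(M)$ preserves each $\cH_n$ and acts on it by an element of $\C[S_n]$. In particular, $B$ is irreducible in $M$. Moreover, in any orthogonal decomposition of $\LL^2(M)$ into $B$-$B$-subbimodules, $\cH_1$ is contained in a single summand, and so is $\cH_2^{\sym}$.
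\end{prop}

\begin{proof}
By Lemma \ref{support}, a bimodular operator $\cH_m \to \cH_n$ has the form $S \otimes 1$, where $S$ intertwines $\pi^{\otimes m}$ and $\pi^{\otimes n}$. Every contraction $T$ on $H_\R$ is a weak limit of orthogonal operators, hence of elements of $\pi(G)$. Therefore $ST^{\otimes m} = T^{\otimes n}S$. The choice $T = 1/2$ gives $S = 0$ when $m \neq n$.

Let $m = n$. Fix an orthonormal basis $(e_j)$ of $H_\R$ and put $\xi = e_1 \otimes \cdots \otimes e_n$. Using diagonal contractions, we see that $S\xi = S'\xi$ for some $S' \in \C[S_n]$. The vectors $T^{\otimes n}\xi$ are total, so $S = S'$.

Thus $\cH_0$, $\cH_1$ and $\cH_2^{\sym}$ are the ranges of projections that are both minimal and central in the algebra of bimodular operators. This gives the remaining assertions.
\end{proof}

We now turn to existence. Let $G_0$ be a countable group, possibly trivial, and represent it on $H_\R$ by an infinite multiple of its regular representation. For $2 \leq n < \infty$, each $a \in \cO(H_\R)^n$ extends this to a representation $\pi_a$ of $G = G_0 \ast \F_n$.

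\begin{prop}\label{generic}
The tuples $a$ for which $\pi_a$ is a dense representation form a dense $G_\delta$ subset of $\cO(H_\R)^n$.
\end{prop}

\begin{proof}
Let $U \subset \cO(H_\R)$ be open and nonempty. The set of $a$ for which $\pi_a(G)$ meets $U$ is open. It is dense, because $\bigcup_d {\rm SO}(d)$ is dense in $\cO(H_\R)$ and almost every pair in ${\rm SO}(d)$ generates a dense subgroup of ${\rm SO}(d)$ \cite{SU35}.

Let $g \in G \setminus \{e\}$. In the norm topology, $\cO(H_\R)^n$ is a connected Banach--Lie group \cite{Ku65}, on which $a \mapsto \pi_a(g)$ is real analytic. This map is not identically $1$, since the regular representation of $G$ is equivalent to some $\pi_a$. So $\{a : \pi_a(g) \neq 1\}$ is norm dense and strongly open. As $G$ has trivial center, Baire's theorem completes the proof.
\end{proof}

\section{Irreducible subfactors of $\Gamma(K_\R)\dpr \rtimes_\rho \Lambda$}

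In this section, $\rho : \Lambda \to \cO(K_\R)$ is any orthogonal representation, $M = M(\Lambda, \rho)$ and $C = \LL(\Lambda)$. Normalizers of subalgebras of $C$ are usually controlled by a mixing assumption on $\rho$. We show that irreducibility of the subalgebra is a substitute for it.

\begin{theo}\label{irreducible}
Let $D \subset M$ be an irreducible subfactor with $D \preceq_M C$. Then there is $w \in \Mat_{1,r}(M)$ such that $ww^* = 1$, $q = w^*w \in \Mat_r(C)$ and
$$w^* \mathcal N_M(D)\dpr w \subset q\Mat_r(C)q.$$
\end{theo}

A bimodule of finite dimension produces a free Poisson element in a relative commutant; for related constructions see \cite{GJS11, KV19}. Such an element has an atom when its rate is less than one. We exclude this with the flip, much as statistical dimensions are bounded below in \cite{DHR71}.

\begin{proof}
Take $q, \varphi, w, R$ as in Lemma \ref{minimal}. Put $\cX = q(\C^r \otimes \LL^2(C))$ and $d = \dim_C \cX < \infty$. We identify $q(\C^r \otimes \LL^2(M))$ with $\cX \otimes \cF(K)$ through $\xi W(\eta) \mapsto \xi \otimes \eta$. Then $D$ acts on the first leg through $\varphi$, and $\Gamma(K_\R)\dpr$ acts from the right on the second leg. Right multiplication by $v_s^*$ is the diagonal action $\xi \otimes \eta \mapsto \xi v_s^* \otimes \cF(\rho(s))\eta$ of $s \in \Lambda$. The joint commutant of these three actions is $R$.

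The commutant of $\Lambda$ on $\cX \otimes K^{\otimes n}$ carries the trace $\Tr_n$ that computes dimensions over $C$. If $\xi_1, \dots, \xi_r$ are the columns of $q$, then
$$\Tr_n(x) = \sum_{i, \eta} \langle x(\xi_i \otimes \eta), \xi_i \otimes \eta \rangle,$$
where $\eta$ runs through an orthonormal basis of $K^{\otimes n}$. Indeed, the $\Lambda$-translates of these vectors form a Parseval frame. Consequently, the partial trace over any one of the $K$-legs takes $\Tr_n$ to $\Tr_{n-1}$. Let $\mathcal D_n$ be the joint commutant of $D$ and $\Lambda$ on $\cX \otimes K^{\otimes n}$. We have $\mathcal D_0 = \C$. A partial trace of a positive element of $\mathcal D_n$ of finite trace is a positive integrable operator affiliated with $\mathcal D_{n-1}$.

Let $f_0$ be the supremum of the projections of finite trace in $\mathcal D_1$. We claim that $f_0 = 0$, and we assume the contrary.

For a nonzero projection $f \in \mathcal D_1$ of finite trace, the partial trace of $f$ is the scalar $\kappa = \Tr_1(f)/d$. Hence, if $(e_j)$ is an orthonormal basis of $K_\R$, the formula
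$$J : \cX \to \cX \otimes K \otimes K, \qquad J\xi = \kappa^{-1/2} \sum_j f(\xi \otimes e_j) \otimes e_j$$
defines an isometry. It does not depend on the basis, so it intertwines the actions of $D$ and of $\Lambda$.

{\em We can choose $f$ with $\kappa \geq 1$.} This is clear if $\Tr_1(f_0) = \infty$. Otherwise, take $f = f_0$. The projection $JJ^* \in \mathcal D_2$ has trace $d$, so both of its partial traces are supported under $f_0$. In leg notation, $JJ^* \leq f_{12}$ and $JJ^* \leq f_{13}$. Tracing out the third leg first, we get
$$d \leq \Tr_2(f_{12} f_{13} f_{12}) = \kappa \Tr_1(f) = \kappa^2 d,$$
as required.

Fix such an $f$ and define
$$S : \cX \otimes \cF(K) \to \cX \otimes K \otimes \cF(K), \qquad S(\xi \otimes \eta) = \sum_j f(\xi \otimes e_j) \otimes W(e_j)\eta.$$
View $K \otimes \cF(K)$ as $\cF(K) \ominus \C\Omega$ and split $W(e_j) = \ell(e_j) + \ell(e_j)^*$. This gives $S = \sqrt{\kappa}\, V + \Pi$, where $V$ is the isometry $\xi \otimes \eta \mapsto J\xi \otimes \eta$, and $\Pi$ is the projection equal to $0$ in degree zero and to $f_{12}$ in positive degrees. So $S$ is bounded. Its defining formula shows that it intertwines the actions of $D$, the actions of $\Lambda$ and the right actions of $\Gamma(K_\R)\dpr$ on the last leg. Since $\Pi V = V$, we obtain
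$$Y := S^*S = \kappa + \Pi + \sqrt{\kappa}\,(V + V^*) \in R.$$

For a unit vector $\xi \in \cX$, the vectors $V^n(\xi \otimes \Omega)$, $n \geq 0$, are orthonormal and span a $Y$-invariant subspace. On it, $Y$ is the Jacobi matrix with diagonal $(\kappa, \kappa + 1, \kappa + 1, \dots)$ and off-diagonal entries $\sqrt{\kappa}$. A square summable eigenvector would be proportional to $(t^n)_{n \geq 0}$ with $0 < |t| < 1$, and the first row would give
$$\kappa + \sqrt{\kappa}\, t = \kappa + 1 + \sqrt{\kappa}\,(t + t^{-1}).$$
This means $t = -\sqrt{\kappa}$, which is impossible for $\kappa \geq 1$. So every eigenprojection of $Y$ vanishes on $\cX \otimes \Omega$. This subspace is cyclic for the right action of $M$, hence $Y$ has no eigenvalue. But $R$ has a nonzero finite dimensional summand. This contradiction proves the claim.

By taking partial traces, it follows that for $n \geq 1$, the algebra $\mathcal D_n$ has no nonzero positive element of finite trace. Let $u \in \mathcal N_M(D)$ and $x = w^*uw$. The closure of $x(\cX \otimes \Omega)$ is invariant under $D$ and $\Lambda$, and its dimension over $C$ is at most $d$. The compression to $\cX \otimes K^{\otimes n}$ of the projection onto this space lies in $\mathcal D_n$ and has finite trace, so it vanishes for $n \geq 1$. Therefore $x \in q\Mat_r(C)q$. For $u = 1$, we get $w^*w \in \varphi(D)' \cap q\Mat_r(C)q = \C q$, that is, $w^*w = q$.
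\end{proof}

\begin{cor}\label{gap}
Assume that $\dim K_\R \geq 2$. Then $M \npreceq_M C$, and no irreducible regular subfactor of $M$ is amenable relative to $C$.
\end{cor}

\begin{proof}
A weakly null sequence of unitaries of $\Gamma(K_\R)\dpr$ shows that $M \npreceq_M C$. The algebra $\langle M, e_C \rangle$ contains $\mathbf B(\cF(K)) \otimes 1$ and $\Gamma(K_\R)\dpr$ is not amenable, so $M$ is not amenable relative to $C$. If an irreducible regular subfactor $D$ were amenable relative to $C$, Theorem \ref{houdayer}(1) would thus give $D \preceq_M C$. Theorem \ref{irreducible} would then give $M \preceq_M C$.
\end{proof}

\section{Recovering $\LL(G)$ and the Gaussian crossed product}

\begin{proof}[Proof of Theorem \ref{thmC}]
We use $\Theta$ to write $M = M(G, \pi) = M(\Lambda, \rho)$, and we put $Q = \Gamma(H_\R)\dpr$, $B = \LL(G)$ and $C = \LL(\Lambda)$. The spaces $\cH_n$ refer to $\pi$, whereas the deformation $(\theta_t)$ refers to $\rho$. Since $\rho$ is faithful and $M$ is not amenable, $\dim K_\R \geq 2$.

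\begin{step}
{\em We have $B \preceq_M C$.}
\end{step}

There are a neighborhood $V$ of $e$ in $G$ and $t \in (0,1)$ such that $\|\theta_t(u_g) - u_g\|_2 \leq 1/10$ for all $g \in V$. Otherwise, we find $g_n \in G$ with $\pi(g_n) \to 1$ and $\|\theta_{1/n}(u_{g_n}) - u_{g_n}\|_2 > 1/10$. Then $u = (u_{g_n})$ belongs to $Q' \cap M^\omega$, and \eqref{theta} gives $\|\theta_t^\omega(u) - u\|_2 \geq 1/10$ for all $t \in (0,1)$. This contradicts Corollary \ref{gap} and Theorem \ref{houdayer}(3).

By Lemma \ref{roelcke}, $G = VFV$ with $F$ finite. After decreasing $t$, the same bound holds on $F$, so that $\|\theta_t(u_g) - u_g\|_2 \leq 3/10$ for all $g \in G$. Let $a$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{\theta_t(u_g)u_g^* : g \in G\}$. Then $\|a - 1\|_2 \leq 3/10$ and $\theta_t(x)a = ax$ for all $x \in B$. Hence $\|\theta_t(u) - u\|_2 \leq 6/10$ for all $u \in \mathcal U(B)$, and Theorem \ref{houdayer}(2) applies.

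\begin{step}
{\em After a unitary conjugacy, $B = C$ and the two gradings agree.}
\end{step}

Since $B$ is irreducible, Theorem \ref{irreducible} lets us identify $M(G, \pi)$, through $x \mapsto w^*xw$, with $q\Mat_r(M(\Lambda, \rho))q$. Here $q \in \Mat_r(C)$ has trace $1$ and $B \subset q\Mat_r(C)q$. Let $\mathcal L_n$ be the space of vectors of $\rho$-degree $n$ in the $\LL^2$-space of this corner. The $\mathcal L_n$ are pairwise orthogonal $B$-$B$-bimodules with sum $\bigoplus_m \cH_m$.

By Proposition \ref{commutant}, $\cH_1 \subset \mathcal L_n$ and $\cH_2^{\sym} \subset \mathcal L_{n'}$ for some $n, n'$. We have $n \geq 1$, because $B$ and the $W(h)$ generate $M$, while $M \npreceq_M C$. Let $h \in H_\R$ be a unit vector. By Lemma \ref{square} for $\rho$, the element $W(h)^2 = 1 + W(h \otimes h)$ has nonzero components in both $\mathcal L_2$ and $\mathcal L_{2n}$. As $W(h \otimes h) \in \mathcal L_{n'}$, we get $n = 1$ and $n' = 2$.

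Suppose that $\mathcal L_0 \neq \cH_0$. By Proposition \ref{commutant}, $\mathcal L_0$ contains an element $y = W(\xi)$ with $0 \neq \xi \in H^{\otimes m}$ and $m \geq 1$. Then $yy^* \in \mathcal L_0$. By Lemma \ref{square} for $\pi$, this element is not orthogonal to $\cH_2^{\sym} \subset \mathcal L_2$, which is absurd. Hence $B = q\Mat_r(C)q$.

We now show by induction that $\cH_m \subset \mathcal L_m$. Assume this up to $m \geq 1$, and let $\eta \in \cH_m$ and $h \in H_\R$. Then $W(h)\eta$ is the sum of $h \otimes \eta$ and a vector of $\cH_{m-1} \subset \mathcal L_{m-1}$. By \eqref{fock} for $\rho$, its component in $\mathcal L_{m+1}$ has norm $\|h\| \|\eta\| = \|h \otimes \eta\|$. So $h \otimes \eta \in \mathcal L_{m+1}$. We conclude that $\cH_m = \mathcal L_m$ for all $m$.

Let $z \in \mathcal Z(C)$ be the central support of $q$, and suppose that $z \neq 1$. Since $M$ is a factor, $zW(k)(1-z) \neq 0$ for some $k \in K_\R$. So there is a nonzero matrix $x$ of $\rho$-degree one with $x = qx(1-z)$. By Lemma \ref{square}, $xx^*$ has a nonzero component in $\mathcal L_2 = \cH_2$. But $\cH_2$ is spanned by the degree two components of the products $yy'$, where $y, y'$ are elements of the corner of degree one. For these, $E_{\Mat_r(C)}(y^*x) \in q\Mat_r(C)(1-z) = \{0\}$, which contradicts \eqref{fock}.

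Thus $z = 1$, and $C$ is a factor because $B$ is. So $q$ is equivalent to $e_{11} \otimes 1$ in $\Mat_r(C)$, and we may take $w$ to be a unitary of $M$. This proves assertion (1). From now on $B = C$, and
$$\cH_n = H^{\otimes n} \otimes \ell^2(G) = K^{\otimes n} \otimes \ell^2(\Lambda)$$
as subspaces of $\LL^2(M)$. In particular, $\dim K = \dim_B \cH_1 = \infty$. We write $W_\pi$ and $W_\rho$ for the two families of generators.

\begin{step}
{\em The two actions of $S_n$ on $\cH_n$ coincide.}
\end{step}

Let $\Sigma_\pi$ and $\Sigma_\rho$ be the two flips on $\cH_2$. The operator $\Sigma_\rho$ is a bimodular selfadjoint unitary and is not scalar. By Proposition \ref{commutant}, $\Sigma_\rho = \pm\Sigma_\pi$. To find the sign, take nonzero $k \in K_\R$ and $h \in H_\R$, and expand
$$W_\rho(k) = \sum_{g \in G} h_g \otimes \delta_g, \qquad W_\pi(h) = \sum_{s \in \Lambda} k_s \otimes \delta_s$$
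with $h_g \in H$ and $k_s \in K$. The vector $\zeta = P_2(W_\rho(k)W_\pi(h))$ equals both $\sum_g h_g \otimes \pi(g)h \otimes \delta_g$ and $\sum_s k \otimes k_s \otimes \delta_s$. Hence
$$\langle \Sigma_\pi\zeta, \zeta \rangle = \sum_g |\langle h_g, \pi(g)h \rangle|^2, \qquad \langle \Sigma_\rho\zeta, \zeta \rangle = \sum_s |\langle k, k_s \rangle|^2.$$
Both are nonnegative and the first is positive for a suitable $h$. So $\Sigma_\rho = \Sigma_\pi$. For either action, the transposition $(i, i+1)$ is the flip of the middle factor of $\cH_{i-1} \otimes_B \cH_2 \otimes_B \cH_{n-i-1} = \cH_n$. This identification depends only on the grading, so the two actions agree.

\begin{step}
{\em The Gaussian crossed products coincide.}
\end{step}

By Step 3, the bimodule $\mathcal S = \bigoplus_n \cH_n^{\sym}$ is the same for $\pi$ and for $\rho$. Let $\mathcal S_0$ be the algebraic direct sum. For $x \in M$ of degree one, define operators on $\mathcal S_0$ by
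$$a(x)\eta = \sqrt{n+1}\, P_{\cH_{n+1}^{\sym}}(x\eta) \quad (\eta \in \cH_n^{\sym}), \qquad \phi(x) = a(x) + a(x^*)^*.$$
They commute with the right action of $B$, and $\phi(x)$ has norm at most $2\sqrt{n+1}\, \|x\|_\infty$ on $\cH_n^{\sym}$. So for selfadjoint $x$, the exponential series defines a unitary $\exp({\rm i}\phi(x))$.

In the coordinates given by $\pi$, the space $\mathcal S$ is the symmetric Fock space of $H$ tensored with $\ell^2(G)$, and $\phi(W_\pi(h)) = \phi_h \otimes 1$, where $\phi_h$ is the usual Gaussian field operator. Hence $B$ and the unitaries $\exp({\rm i}\phi(W_\pi(h)))$, $h \in H_\R$, generate $N_\pi = \LL^\infty(X_\pi) \rtimes G$ in its standard representation. The commutant $N_\pi'$ is generated by the right action of $B$ and the unitaries $\exp({\rm i}\psi_h)$, where $\psi_h(\eta \otimes \delta_g) = \phi_{\pi(g)h}\eta \otimes \delta_g$. In the same way, $\rho$ yields $N_\rho = \LL^\infty(X_\rho) \rtimes \Lambda$ acting on $\mathcal S$.

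Let $\eta, \eta' \in \mathcal S_0$ have finite support in $G$. The identity
$$\langle \phi(x)\psi_h\eta, \eta' \rangle = \langle \phi(x)\eta, \psi_h\eta' \rangle$$
holds for $x = W_\pi(h')u_g$, since then $\phi(x) = (\phi_{h'} \otimes 1)u_g$. Both sides are linear and $\|\cdot\|_2$-continuous in $x$, so it holds for every $x \in M$ of degree one. Thus $\phi(W_\rho(k))$ and $\psi_h$ commute on $\mathcal S_0$. Both operators are $O(\sqrt{n+1})$ on $\cH_n^{\sym}$, so the double exponential series converges absolutely on $\mathcal S_0$ and the exponentials commute as well. This shows that $N_\rho \subset N_\pi$. By symmetry, $N_\rho = N_\pi$, which is assertion (2).
\end{proof}

\section{W$^*$-superrigidity}

The middle part of the next proof is a version of Popa's conjugacy criterion \cite[Section 5]{Po06b}. It is short in our situation, so we give it in full.

\begin{proof}[Proof of Theorem \ref{thmA}]
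By Theorem \ref{thmC}, we may assume that $B = \LL(G) = \LL(\Lambda)$, that the gradings agree, and that
$$N = \LL^\infty(X_\pi) \rtimes G = \LL^\infty(X_\rho) \rtimes \Lambda.$$
The bimodule $\cH_1$ is irreducible, so $\pi$ and $\rho$ are irreducible. They are also faithful and infinite dimensional. Hence both Gaussian actions are essentially free and weakly mixing. Put $X = X_\pi$ and $A = \LL^\infty(X)$. Since $G$ is $\mathcal C$-rigid, there is $y \in \mathcal U(N)$ with $y^*\LL^\infty(X_\rho)y = A$. The unitaries $n_s = y^*v_sy$ normalize $A$ and define a weakly mixing action $(s, x) \mapsto s \cdot x$ of $\Lambda$ on $X$.

Identify $\LL^2(N)$ with $\LL^2(X, \LL^2(B))$ by sending $ba$ to $x \mapsto a(x)b$, for $b \in B$ and $a \in A$. Let $\Xi$ be the function corresponding to $y$. As $E_A(y^*y) = 1$, we have $\|\Xi(x)\|_2 = 1$ almost everywhere. Put $\mathcal G = \{tu_g : t \in \T, g \in G\}$. By freeness, $n_s = \sum_g u_g a_g$, where $|a_g|$ is the indicator function of $\{x : s \cdot x = gx\}$. So the relation $v_sy = yn_s$ implies that
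\begin{equation}\label{orbit}
v_s\, \Xi(x) \in \Xi(s \cdot x)\, \mathcal G \quad \text{for almost every } x.
\end{equation}

By \eqref{orbit}, the function $(x, x') \mapsto \inf_{u \in \mathcal G} \|\Xi(x) - \Xi(x')u\|_2$ is invariant under the diagonal action of $\Lambda$. It is essentially constant by weak mixing, and the constant is $0$ because $\LL^2(B)$ is separable. The right $\mathcal G$-orbits of unit vectors are closed, since $u_g \to 0$ weakly as $g$ leaves the finite subsets of $G$. So there is a unit vector $\xi \in \LL^2(B)$ with $\Xi(x) \in \xi\mathcal G$ almost everywhere. Now \eqref{orbit} gives $v_s\xi \in \xi\mathcal G$ for all $s \in \Lambda$. Hence $\xi\xi^* \in \LL^1(B)$ commutes with the factor $B$, and $\xi$ is a unitary of $B$ with $\xi^*v_s\xi \in \mathcal G$.

Conjugation by $\xi$ preserves $B$ and the grading, so we may assume that $v_s \in \mathcal G$ for all $s$. Both $(u_g)$ and $(v_s)$ are orthonormal bases of $\LL^2(B)$. Therefore $u_g = \gamma(g)v_{\delta(g)}$ for an isomorphism $\delta : G \to \Lambda$ and a character $\gamma$.

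Finally, identify $\Lambda$ with $G$ through $\delta$ and apply Lemma \ref{support} to the map $h \mapsto W_\pi(h) \in K \otimes \ell^2(\Lambda)$. We get $W_\pi(h) = W_\rho(Th)$ for an equivariant isometry $T : H \to K$. It maps $H_\R$ into $K_\R$, since $W_\pi(h)$ is selfadjoint for real $h$. It is onto, since the $W_\pi(h)$ generate $\cH_1$ as a right $B$-module.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Assertion (1) follows from Theorem \ref{thmA} and Proposition \ref{generic}, with $\mathcal T_n$ the set of dense representations.

For (2), the group $\Hom(G, \T) \rtimes \mathcal N$ acts faithfully on $M$, and it maps onto $\Out(M)$ by Theorem \ref{thmA}. Suppose that one of its elements acts as $\Ad u$. Then $u$ normalizes both $B$ and $Q$. By Proposition \ref{commutant}, every nonzero subbimodule of $\bigoplus_{n \geq 1}\cH_n$ has infinite dimension over $B$, so $u \in B$. As $Q$ is irreducible, $u \in Qu_g$ for some $g \in G$. Hence $u \in \T u_g$, and the kernel is $\pi(G)$.
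\end{proof}

\section{Crossed products by hyperbolic groups}

Hyperbolic groups and countable free groups are weakly amenable and bi-exact (see \cite{Oz08} and \cite[Chapters 12 and 15]{BO08}). For a trace preserving action $\Lambda \curvearrowright P$ with crossed product $M$, we denote by $P^\omega \rtimes \Lambda$ the subalgebra of $M^\omega$ generated by $P^\omega$ and the $v_s$. The first assertion below is a known type of consequence of bi-exactness (compare \cite{Oz10, HI16}).

\begin{prop}\label{biexact}
Let $\Lambda$ be nonamenable, weakly amenable and bi-exact, let $M = P \rtimes \Lambda$, and let $D \subset M$ be an irreducible subfactor.
\begin{enumerate}
\item If $D$ is not amenable relative to $P$, then $D' \cap M^\omega \subset P^\omega \rtimes \Lambda$.
\item If $D$ is regular and $D \npreceq_M P$, the same inclusion holds.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Consider the $M$-$M$-bimodules $\mathcal L = \LL^2(M^\omega) \ominus \LL^2(P^\omega \rtimes \Lambda)$ and $\mathcal E = \LL^2(M) \otimes_P \LL^2(M)$. We may view $\mathcal E$ as $\LL^2(M) \otimes \ell^2(\Lambda)$, where $bv_s$ acts on the left by $bv_s \otimes \lambda_s$ and the right action is on the first leg. Bi-exactness provides unit vectors $\zeta_x \in \ell^2(\Lambda)$, $x \in \Lambda$, with $\|\zeta_{sxt} - \lambda_s\zeta_x\| \to 0$ as $x \to \infty$, for all $s, t \in \Lambda$. Let $U : \LL^2(M) \to \mathcal E$ be the isometry $bv_x \mapsto bv_x \otimes \zeta_x$.

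A vector of $\mathcal L$ is represented by a sequence each of whose Fourier coefficients tends to $0$ along $\omega$. So the ultrapower of $U$ is bimodular on $\mathcal L$ over the algebraic crossed product $M_0$. Hence $\|T\|_{\mathcal L} \leq \|T\|_{\mathcal E}$ for $T \in M_0 \otimes_{\alg} M_0^{\op}$.

By weak amenability, there are finitely supported Herz--Schur multipliers on $\Lambda$, of norm at most some constant $c$, that tend to $1$ pointwise. They induce maps $m_i : M \to M_0$ converging to the identity pointwise $\ast$-strongly. In the picture $\mathcal E = \ell^2(\Lambda) \otimes \LL^2(P) \otimes \ell^2(\Lambda)$, the map $m_i \otimes m_i^{\op}$ is a Schur multiplier in the two outer legs, of norm at most $c^2$. For $T \in M \otimes_{\alg} M^{\op}$, we deduce that
$$\|T\|_{\mathcal L} \leq \liminf_i \|(m_i \otimes m_i^{\op})(T)\|_{\mathcal L} \leq c^2\|T\|_{\mathcal E}.$$
A bounded $\ast$-homomorphism is contractive, so $\mathcal L$ is weakly contained in $\mathcal E$.

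Let $x \in D' \cap M^\omega$ and $y = x - E_{P^\omega \rtimes \Lambda}(x)$. Then $y \in \mathcal L$ commutes with $D$, and $E_M(yy^*) \in D' \cap M = \C$. If $y \neq 0$, the map $a \mapsto ay/\|y\|_2$ embeds the $M$-$D$-bimodule $\LL^2(M)$ into $\mathcal L$. Then $D$ is amenable relative to $P$.

(2) By \cite[Theorem 1.4]{PV14b}, if a subalgebra $D$ is amenable relative to $P$ and $D \npreceq_M P$, then $\mathcal N_M(D)\dpr$ is amenable relative to $P$. As $\Lambda$ is nonamenable, $M$ is not amenable relative to $P$. So (1) applies.
\end{proof}

\begin{lem}\label{torsionfree}
Let $M = P \rtimes \Lambda$ with $P$ a finite factor and $\Lambda$ torsion-free.
\begin{enumerate}
\item An irreducible subfactor $D$ with $D \preceq_M P$ can be unitarily conjugated into $P$.
\item If also $M = Q \rtimes G$, with $Q$ irreducible and $Q \subset P$, then there is a surjective homomorphism $\delta : G \to \Lambda$ such that $u_g \in Pv_{\delta(g)}$ and $P = Q \rtimes \ker\delta$.
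\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $q, \varphi, w, R$ as in Lemma \ref{minimal}. Each term $x_sv_s$ of the Fourier expansion of an element of $R$ lies in $R$. It is a scalar multiple of a unitary of $R$, because $R \cap \Mat_r(P) = \C q$. If $x_s \neq 0$ for some $s \neq e$, this is a Haar unitary, since $s$ has infinite order. That cannot happen, as $R$ has a finite dimensional summand. So $R = \C q$ and $w^*w = q$. Since $P$ is a factor, $q$ is equivalent to $e_{11} \otimes 1$ in $\Mat_r(P)$.

(2) Each term $y$ of the Fourier expansion of $u_g$ over $\Lambda$ satisfies $u_g^*y \in Q' \cap M = \C$. So there is exactly one nonzero term, and $u_g \in Pv_{\delta(g)}$ for a homomorphism $\delta$. The rest follows from $\LL^2(M) = \bigoplus_g \LL^2(Q)u_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Put $Q = \Gamma(H_\R)\dpr$ and $B = \LL(G)$. By Lemma \ref{torsionfree}, it suffices to show that $Q \preceq_M P$. If this fails, Proposition \ref{biexact} gives $Q' \cap M^\omega \subset P^\omega \rtimes \Lambda$.

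There are then a neighborhood $V$ of $e$ in $G$ and a finite set $E \subset \Lambda$ such that every $u_g$, $g \in V$, is within $1/3$ of $\bigoplus_{s \in E}\LL^2(P)v_s$. Otherwise, a sequence with $\pi(g_n) \to 1$ would give an element of $Q' \cap M^\omega$ at distance at least $1/3$ from $P^\omega \rtimes \Lambda$.

Write $G = VFV$ with $F$ finite. For any sequence $(g_n)$ in $G$, we get $(u_{g_n}) = au_fb$, where $f \in F$ and $a, b \in \mathcal U(M^\omega)$ are within $1/3$ of their expectations onto $P^\omega \rtimes \Lambda$. So $(u_{g_n})$ is within $2/3$ of $P^\omega \rtimes \Lambda$, and is not orthogonal to it. By Popa's criterion, $B \preceq_M P$.

By Lemma \ref{torsionfree}(1), we may assume that $B \subset P$. Proposition \ref{commutant} then gives $\cH_1 \subset \LL^2(P)v_s$ for a single $s \in \Lambda$. As $\cH_1$ is stable under adjoints, $s = s^{-1}$, whence $s = e$. Thus $M = P$, a contradiction.
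\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
Write $M = M(G, \pi) = M(\Lambda, \rho)$, and put $Q = \Gamma(H_\R)\dpr$, $P = \Gamma(K_\R)\dpr$ and $C = \LL(\Lambda)$. Both representations have dimension at least $2$, being faithful. Choose $g_n \neq e$ with $\pi(g_n) \to 1$. The unitary $u = (u_{g_n})$ lies in $Q' \cap M^\omega$ and is orthogonal to $M$.

We first show that $Q \preceq_M P$. If not, $u \in P^\omega \rtimes \Lambda$ by Proposition \ref{biexact}. For the deformation attached to $\rho$, we also have $\|\theta_t^\omega(u) - u\|_2 \to 0$, by Corollary \ref{gap} and Theorem \ref{houdayer}(3). In view of \eqref{theta}, these two facts say that, inside the Hilbert space ultrapower of $\LL^2(M)$,
$$u \in \cF_\omega \otimes \ell^2(\Lambda), \qquad \text{where } \cF_\omega = \bigoplus_{n \geq 0} (K^{\otimes n})_\omega.$$

Let $\mathcal Y \subset \cF_\omega$ be the space of vectors that are orthogonal to $\Omega$ and annihilated by every $\ell(k)^*$, $k \in K$. The creation operators raise the degree, so their Wold decomposition reads $\cF_\omega = \cF(K) \otimes (\C\Omega \oplus \mathcal Y)$. The space $\mathcal Y$ is invariant under $\Lambda$, and under the right creation and annihilation operators by vectors of $K$. Put $\mathcal Z = \mathcal Y \otimes \ell^2(\Lambda)$, which is a normal left $C$-module by Fell's absorption principle. Since $u \perp M$, we have
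$$u \in \cF(K) \otimes \mathcal Z \cong \LL^2(M) \otimes_C \mathcal Z.$$

Let $M_1$ be the $\ast$-algebra generated by the $W(k)$ and the $v_s$. Its left action on $\LL^2(M) \otimes_C \mathcal Z$ extends to a normal representation of $\langle M, e_C \rangle$, in which $e_C$ is the projection onto $\mathcal Z$. By Kaplansky's density theorem, each $x \in M$ sends the vector $u$ to $xu$. The right action of $M_1$ preserves $\mathcal Z$ and commutes with the left action, so it commutes with $\langle M, e_C \rangle$. Let $a \in \mathcal U(Q)$, and choose contractions $a_i \in M_1$ with $\|a_i - a\|_2 \to 0$. For $T \in \langle M, e_C \rangle$,
$$\langle T(au), au \rangle = \lim_i \langle T(ua_i), ua_i \rangle = \lim_i \langle Tu, ua_ia_i^* \rangle = \langle Tu, u \rangle.$$
So $Q$ is amenable relative to $C$, contrary to Corollary \ref{gap}.

Thus $Q \preceq_M P$. By Lemma \ref{torsionfree}, after a unitary conjugacy, $P = Q \rtimes \ker\delta$ and $u_g \in Pv_{\delta(g)}$ for a surjection $\delta : G \to \Lambda$. Suppose that $\ker\delta$ is nontrivial. Being normal in a torsion-free non-elementary hyperbolic group, it contains two elements $k_1, k_2$ with trivial common centralizer. For each $n$, let $k'_n$ be a nontrivial element among the commutators $[g_n, k_1]$ and $[g_n, k_2]$. Then $k'_n \in \ker\delta$ and $\pi(k'_n) \to 1$, so $(u_{k'_n})$ is a unitary of trace zero in $Q' \cap P^\omega$.

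On the other hand, $Q$ is a nonamenable irreducible subfactor of $P \cong \C \rtimes \F_{\dim K_\R}$. Proposition \ref{biexact}(1) gives $Q' \cap P^\omega = Q' \cap P = \C$, a contradiction.

Hence $\delta$ is an isomorphism and $P = Q$. The unitaries $u_gv_{\delta(g)}^* \in P$ form a cocycle that perturbs $\sigma_\rho \circ \delta$ into $\sigma_\pi$. Conversely, cocycle conjugate actions have isomorphic crossed products.
\end{proof}

\end{document}
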